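\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Lc}{\mathbb{L}\langle 1\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{Homotopy invariance of 4-manifold decompositions: surgery without stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact topological 4-manifold whose fundamental group is a free product of finite groups and torsionfree groups satisfying the Farrell--Jones Conjecture. If $X$ is non-orientable, assume there is no 2-torsion. We show that the surgery sequence of $X$ is exact up to $h$-cobordism, with no stabilization and no assumption that the group is good. Hence connected sum decompositions with such factors are invariants of homotopy equivalence, up to $h$-cobordism.

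The geometric input holds for every fundamental group: Wall realization is possible in dimension 4 for all elements in the image of the assembly map.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homotopy invariance of connected sums---without stabilization}

Manifolds are topological. Structure sets, normal invariants and cobordisms are taken relative to the boundary. For a compact connected 4-manifold $X$, write $\pi$ for the fundamental group, $\omega$ for the orientation character, and $\cS^h(X)$ for the set of $h$-bordism classes of homotopy equivalences $X' \to X$. All $L$-groups and $\bL$-homology groups are twisted by $\omega$, which we suppress.

\begin{defn}[Khan \cite{Khan}]
The manifold $X$ \textbf{has class $SES^h_+$} if the following hold.
\begin{itemize}
\item The group $L_5^h(\pi)$ acts on $\cS^h(X)$, with $h$ and $y\cdot h$ joined by a normal bordism of surgery obstruction $y$.
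\item The resulting sequence of based sets is exact:
\[
\cN(X\times I) \xrightarrow{\sigma_5} L_5^h(\pi) \longrightarrow \cS^h(X) \xrightarrow{\eta} \cN(X) \xrightarrow{\sigma_4} L_4^h(\pi).
\]
\item For each structure $X'\to X$, every element of $\Wh(\pi)$ is the torsion of an $h$-cobordism on $X'$.
\end{itemize}
\end{defn}

A group is \emph{good} if it satisfies the $\pi_1$-Null Disc Lemma. Finitely generated virtually nilpotent groups are good. Our starting point is \cite[Thm.~11.3A]{FQ} together with the Main Theorem of \cite[Thm.~1.7]{Khan}.

\begin{thm}[Freedman--Quinn, Khan]\label{thm:old}
Let $X$ be a compact connected 4-manifold. In Parts (2) and (3), assume $\pi$ is 2-torsionfree if $X$ is non-orientable.
\begin{enumerate}
\item If $\pi$ is good, then $X$ has class $SES^h_+$.
\item If $\pi$ is a free product of good groups, then $X\# r(S^2\times S^2)$ has class $SES^h_+$ for some $r\geq 0$.
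\item If $X\simeq X_1\#\cdots\# X_n$ and each $X_i$ has class $SES^h_+$, then so does $X$, and $\#:\prod_i \cS^h(X_i)\to\cS^h(X)$ is a bijection.
\end{enumerate}
\end{thm}

We replace goodness by an algebraic condition. Let $\bL$ be the periodic quadratic $L$-spectrum of $\Z$, and $\Lc$ its 1-connective cover.

\begin{defn}
A torsionfree group $\Gamma$ \textbf{has class $FJ$} if $\Wh(\Gamma)=0$ and the assembly maps $H_*(B\Gamma;\bL)\to L^h_*(\Gamma)$ are bijective for all orientation characters.
\end{defn}

This follows from the Farrell--Jones Conjecture in $K$- and $L$-theory. So the class contains the torsionfree groups that are hyperbolic, $\mathrm{CAT}(0)$, virtually solvable, or cocompact lattices in virtually connected Lie groups \cite{BL,Wegner,BFL}. It is closed under free products \cite{Stallings,Cappell}. Call a group \textbf{admissible} if it is a free product of finite groups and torsionfree groups of class $FJ$. Here is our Main Theorem.

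\begin{thm}\label{thm:main}
Let $X$ be a compact connected 4-manifold. If $X$ is non-orientable, assume $\pi$ is 2-torsionfree.
\begin{enumerate}
\item If $\pi$ is admissible, then $X$ itself has class $SES^h_+$.
\item Suppose $X\simeq X_1\#\cdots\#X_n$, where each $\pi_1(X_i)$ is admissible or good. Then $X$ has class $SES^h_+$, and the following function is a bijection:
\[
\#:\prod_{i=1}^n\cS^h(X_i)\longrightarrow\cS^h(X).
\]
\end{enumerate}
\end{thm}

Thus $r=0$ in Theorem~\ref{thm:old}(2) when the factors are finite or torsionfree virtually solvable, and the conclusion extends to all torsionfree Farrell--Jones groups. No condition is placed on the intersection form, the boundary, or the cohomological dimension of $\pi$.

\begin{cor}
Let $X_1,\dots,X_n$ be compact connected 4-manifolds whose fundamental groups are torsionfree of class $FJ$. Every homotopy equivalence $M\to X_1\#\cdots\#X_n$ is $s$-bordant to a connected sum of homotopy equivalences $M_i\to X_i$, and these are unique up to $s$-bordism. \qed
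\end{cor}

\begin{exm}
If $X$ is orientable and $\pi$ is free, then $\sigma_5$ is onto and $\ker\sigma_4\cong H_2(X;\Z/2)$. Hence $\cS^h(X)\cong H_2(X;\Z/2)$. Part (1) also covers $PSL(2,\Z)$ and the group $(C_3\times C_3)*(C_5\times C_5)$. For the latter, $X$ need not be homotopy equivalent to a corresponding connected sum \cite{KLT}.
\end{exm}

\begin{exm}
Let $X$ be orientable, with the fundamental group of a closed orientable hyperbolic 5-manifold. The cokernel of $\sigma_5$ is rationally $H_5(\pi;\mathbb{Q})=\mathbb{Q}$. Hence $\cS^h(X)$ is infinite.
\end{exm}

\begin{rem}
Outside the good groups, earlier results treat special situations. Krushkal and Lee \cite{KrLee} solve closed surgery problems with free fundamental group and intersection form extended from $\Z$. Cases of exactness at $\cN(X)$ appear in \cite{Hillman,Khan07,HR}. The $s$-cobordism classifications in \cite[\S1.3]{Khan} and \cite{KL} concern cases where $\sigma_5$ is onto. Controlled surgery \cite{PQR} applies when $X$ has a $(\delta,1)$-connected map to the control space, which we do not assume.
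\end{rem}

\begin{rem}
Recent preprints announce that no group containing a nonabelian free group is good \cite{OAI1}, and that closed aspherical 4-manifolds with the same hyperbolic fundamental group need not be homeomorphic \cite{OAI2}. We do not use them. They indicate that Theorem~\ref{thm:main} is out of reach of disc embedding in $X$, and that $h$-cobordism cannot be improved to homeomorphism.
\end{rem}

\subsection{Realization for arbitrary fundamental groups}

We identify $\cN(X)$ with $H_4(X;\Lc)$, so that $\sigma_4$ is the assembly map \cite[\S18, App.~A]{RanTOP}. The next theorem has no hypothesis on $\pi$ or $\omega$.

\begin{thm}\label{thm:real}
Let $X$ be any compact connected 4-manifold.
\begin{enumerate}
\item Suppose $y\in L_5^h(\pi)$ lies in the subgroup generated by the images of $H_5(B\pi;\bL)$ and of $L_5^h(G)$, for finite $G\leq\pi$. Then there is a normal bordism from $\id_X$ to a homotopy equivalence with surgery obstruction $y$.
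\item Let $K$ be a finite connected 2-complex with finite fundamental group $G$, and let $\phi:K\to X$ be $\pi_1$-injective. If $x\in H_4(K;\Lc)$ assembles to $0\in L_4^h(G)$, then $\phi_*x$ is the normal invariant of a homotopy equivalence.
\item Suppose $t\in\Wh(\pi)$ is a sum of elements coming from finite subgroups. Then $t$ is the torsion of an $h$-cobordism on $X$.
\end{enumerate}
\end{thm}

The idea is as follows. An assembled class is represented by many small spheres, lying over a fine 2-complex. This 2-complex need not embed in $X$, and its double points are uncontrolled. We resolve them with $S^2\times S^2$ summands and add the new spheres to the surgery kernel. The nilpotency of Milnor's link groups \cite{Milnor} then lets us pull the enlarged kernel apart into $\pi_1$-null pieces, to which Chapter~6 of \cite{FQ} applies. Milnor groups were applied to surgery kernels by Freedman and Teichner \cite{FT}. Our combination of them with control appears to be new.

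\begin{rem}
One would like every compact 4-manifold to have class $SES^h_+$. We neither prove nor disprove this. Our method does not realize Nil or UNil elements, and it says nothing about Poincar\'e targets that are not manifolds. For free products of good groups that are not admissible, Theorem~\ref{thm:main} removes the stabilization only when $X$ is a homotopy connected sum.
\end{rem}

Section~\ref{sec:language} fixes the language. Sections~\ref{sec:control} and \ref{sec:finite} prove two separation theorems. The results of the Introduction are deduced in Section~\ref{sec:proofs}.

\section{The language of hyperbolic families}\label{sec:language}

Surfaces are generically immersed. We use topological general position and transversality freely \cite{FQ,PRT}. We write $\lambda$, $\mu$, $\wt\mu$ for the equivariant intersection number, self-intersection number, and reduced self-intersection number.

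\begin{defn}
A \textbf{hyperbolic family} in a connected 4-manifold $M$ is a finite collection $Z=\{a_i,b_i\}$ of immersed 2-spheres with
\[
\lambda(a_i,b_j)=\delta_{ij},\qquad \lambda(a_i,a_j)=\lambda(b_i,b_j)=0,\qquad \wt\mu(a_i)=\wt\mu(b_i)=0 .
\]
We also write $Z$ for the union of the spheres. The family is \textbf{null} if every loop in $Z$ is null-homotopic in $M$. Equivalently, the spheres have lifts to the universal cover $\wt M$ whose union $\wh Z$ is disjoint from its nontrivial translates.
\end{defn}

After local cusp homotopies, the spheres are framed and have $\mu=0$. The factors of $S^2\times S^2$ summands form a null family, which we call \emph{standard}. We use two embedding theorems.

\begin{thm}[Freedman--Quinn]\label{thm:FQ}
Let $Z$ be a hyperbolic family in $M$.
\begin{enumerate}
\item If $\pi_1(M)$ is good, then $Z$ is homotopic to a standard family. Here $M$ may be noncompact.
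\item If $M$ is compact and $Z$ is null, then there is an $s$-cobordism $(W;M,M')$ in which $Z$ is homotopic to a standard family of $M'$.
\end{enumerate}
\end{thm}

Part (1) is the Hyperbolic Embedding Theorem of \cite[\S2]{PRT}. Part (2) is \cite[Thm.~6.1]{FQ}; see also \cite[Thm.~4.2]{CKP}.

\begin{lem}\label{lem:milnor}
Let $V$ be a simply connected 4-manifold without boundary. Let $\Sigma$ be a properly immersed surface in $V$, each component of which carries one of at most $\ell$ labels. Put $P=\pi_1(V-\Sigma)$. Let $P_\alpha$ be the normal subgroup generated by the meridians of label $\alpha$, and put $Q=\prod_\alpha[P_\alpha,P_\alpha]$.
\begin{enumerate}
\item The group $P/Q$ is nilpotent of class at most $\ell$.
\item A finger move between sheets of the same label divides $P$ by the normal closure of an element of $Q$. Any given element of $Q$ is killed by finitely many such moves.
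\item The element in (2) is still killed if we simultaneously make sufficiently thin finger moves along other disjoint arcs, possibly passing through $V$ from a larger manifold.
\end{enumerate}
\end{lem}

\begin{proof}
Meridians generate $P$. So $P/Q$ is a product of at most $\ell$ abelian normal subgroups, and (1) is Fitting's theorem.

Two based meridians $m,m'$ determine an arc $\gamma$ from $\Sigma$ to $\Sigma$. A finger move along $\gamma$ imposes exactly the relation $[m,m']=1$ \cite{Casson}. Such commutators, with equal labels, normally generate $Q$. This gives (2).

For (3), choose disjoint neighborhoods of all the arcs. Removing arcs does not change $P$. So a singular planar surface in $V-\Sigma$, missing all the arcs, joins the given loop to commutator loops in the neighborhoods of its own arcs. Thin fingers miss this planar surface. After the moves, each commutator loop is null-homotopic in its own neighborhood, in the complement of the surface.
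\end{proof}

\begin{lem}\label{lem:thicken}
Let $K$ be a finite simplicial 2-complex, and let $\phi:K\to\operatorname{int}X$ be generic, with $r$ double points. Put $X_1=X\#r(S^2\times S^2)$, with the sums taken at these points, and let $Z_0$ be the standard family. There is a handlebody $N\subset X_1$, with one $i$-handle for each $i$-simplex of $K$, such that:
\begin{enumerate}
\item there is a homotopy equivalence $\rho:N\to K$ taking each handle into its simplex, and $\phi\rho$ is homotopic to $N\to X_1\to X$;
\item $Z_0\cap N$ consists of disjoint parallel copies of cocores of 2-handles;
\item the pair of spheres at a double point meets only the handles of the simplices that cross there.
\end{enumerate}
\end{lem}

\begin{proof}
The 0- and 1-handles form a thin neighborhood of the embedded 1-skeleton. Outside it, the 2-simplices are immersed discs. Replace a small ball around each double point by $S^2\times S^2$ minus a ball around $(u,v)$. The punctured spheres $S^2\times v$ and $u\times S^2$ are disjoint discs bounding the Hopf link, and we use them to replace the two sheets. Each of the standard spheres $S^2\times v'$ and $u'\times S^2$ meets one of these discs once and misses the other. Now thicken the embedded 2-simplices.
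\end{proof}

For a free $\Z\pi$-module $F$, write $H(F)=F\oplus F^*$ for the hyperbolic quadratic form. The next lemma is Wall's construction \cite[Thm.~6.5]{Wall}, with an $s$-cobordism inserted.

\begin{lem}\label{lem:wall}
Let $M=X\#k(S^2\times S^2)\#r(S^2\times S^2)$. Identify $H(F)$, where $F$ is free of rank $k$, with the span of the standard family in the first $k$ summands. Let $Z_0=\{p_j,q_j\}$ be the standard family in the last $r$ summands. Let $Z=\{a_i,b_i\}$ be a hyperbolic basis of $H(F)$, and suppose $Z\cup Z_0$ is homotopic to a null family.
\begin{enumerate}
\item There is a normal bordism from $\id_X$ to a homotopy equivalence whose obstruction is the formation $(H(F);F,\langle a_i\rangle)$.
\item If the $a_i$ form a basis of $F^*$, with matrix $\alpha$, then this bordism is an $h$-cobordism with torsion $[\alpha]$.
\end{enumerate}
Both statements hold up to the usual sign conventions.
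\end{lem}

\begin{proof}
Attach trivial 2-handles to $X\times I$ to reach $M$, so that the belt spheres are the basis of $F$ and the $p_j$. Attach the $s$-cobordism of Theorem~\ref{thm:FQ}(2). Then attach 3-handles along the embedded spheres $a_i$ and $q_j$. These are null-homotopic in $X$, so the normal map extends.

The surgeries remove $S^2\times S^2$ summands that carry the whole kernel. Hence the new end is a homotopy equivalence. The kernel formation is the stated one plus the trivial formation $(\langle p_j,q_j\rangle;\langle p_j\rangle,\langle q_j\rangle)$. In (2), the $s$-cobordism contributes no torsion, and the boundary map from 3-handles to 2-handles is $\alpha\oplus1$.
\end{proof}

\section{A controlled separation theorem}\label{sec:control}

Let $B$ be a finite connected simplicial complex with $\pi_1(B)=\pi$. Give $\wt B$ the standard path metric, scaled so that nontrivial deck transformations move every point at least $10$.

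\begin{defn}
A \textbf{geometric module} is a finitely generated based free $\Z\pi$-module in which each basis element $s$ has a \textbf{position} $|s|\in\wt B$. We put $|gs|=g|s|$, and dual basis elements have the same position. A homomorphism has \textbf{radius at most $\eps$} if the image of each $s$ is an integral combination of elements $gt$ with $|gt|$ within $\eps$ of $|s|$.
\end{defn}

The following is a standard consequence of the cycle description of assembly.

\begin{prop}\label{prop:squeeze}
Let $y\in L_5^h(\pi)$ be in the image of $H_5(B;\bL)$. For each $\eps>0$, there are geometric modules $F,F'$ and an isometry $\Phi:H(F')\to H(F)$ of radius at most $\eps$ such that $(H(F);F,\Phi F')$ represents $y$.
\end{prop}

\begin{proof}
Fix $n>\dim B$ with $n\equiv1 \pmod 4$. By periodicity, $y$ is assembled from $H_n(B;\bL\langle0\rangle)$. We use the following fact. For every $\eps>0$, such a class is represented by an $n$-dimensional quadratic Poincar\'e complex of geometric modules of radius at most $\eps$. The bound covers the differentials, the quadratic structure, a homotopy inverse of the duality map, and the homotopies. One obtains this complex by gluing the pieces of a finely subdivided cycle; see \cite[\S3]{Yamasaki} and \cite[\S5]{PQR}, and \cite[\S14, App.~A]{RanTOP} for twisted cycles.

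Let $\mathbb A$ be the additive category with involution whose objects are sequences of geometric modules, and whose morphisms are sequences of homomorphisms with radii tending to $0$. Taking $\eps=1,\frac12,\frac13,\dots$ gives an $n$-dimensional quadratic Poincar\'e complex over $\mathbb A$. Over any additive category with involution, $L_n$ is the Witt group of nonsingular formations, and the inclusion of a lagrangian extends to an isometry from its hyperbolic form \cite{RanAdd}. So the complex is cobordant to a formation $(H(F);F,\Phi F')$, with $\Phi$ an isometry in $\mathbb A$. Each term of this sequence represents $y$. Take a sufficiently late term.
\end{proof}

\begin{thm}\label{thm:separate}
Given $X$ and $B$, there is $\eps>0$ with the following property. Let $\Phi:H(F')\to H(F)$ be an isometry of radius at most $\eps$, and let $Z$ be the image of the standard hyperbolic basis. Then the hypothesis of Lemma~\ref{lem:wall} holds for some $r$.
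\end{thm}

\begin{proof}
\emph{Step 1: constants.}
Partition a bounded set of orbit representatives in $\wt B$ into sets $B_1,\dots,B_d$ of diameter at most $1$. Fix a map $\phi_0:B^{(2)}\to\operatorname{int}X$ inducing the identity of $\pi$. Fix a compact set $\Omega\subset\wt X$ whose translates cover $\wt X$, and a compact neighborhood $\Omega'$ of it.

Let $C_0$ be the union of the simplices $\sigma$ of $\wt B$ for which $\wt\phi_0(\sigma^{(2)})$ meets $\Omega'$. It is compact. Let $C$ be the closed 1-neighborhood of $C_0\cup B_1\cup\dots\cup B_d$. Choose $\ell$ so that each ball of radius $1$ meets $gC$ for at most $\ell/(d+1)$ elements $g\in\pi$. It is essential that $\ell$ is chosen before $\eps$.

For $\delta>0$, choose an iterated barycentric subdivision $B^\delta$ whose closed vertex stars have diameter less than $\delta$. Choose $0<\beta(\delta)<\delta$ so that every ball of radius $2\beta(\delta)$ in $\wt B$ lies in one of these stars. Put $R_d=1$, and define downwards
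\[
\delta_j=\frac{R_{j+1}}5,\qquad R_j=\frac{\beta(\delta_j)}{2\ell+1}\qquad(j=d-1,\dots,1).
\]
Finally put $\delta_0=R_1$ and $\eps=\beta(\delta_0)/2$.

\emph{Step 2: the initial configuration.}
Let $K$ be the 2-skeleton of an iterated barycentric subdivision of $B$ that refines every $B^{\delta_j}$ and has mesh less than $\eps$. Compose a simplicial approximation $K\to B^{(2)}$ of the inclusion with $\phi_0$, and perturb slightly to a generic map $\phi$. Lemma~\ref{lem:thicken} gives $N\subset X_1$, $\rho$ and $Z_0$.

For each basis element $t$ of $F$, add an $S^2\times S^2$ summand in the 0-handle of a vertex at distance less than $\eps$ from $|t|$. Do this equivariantly in the universal cover, and extend $\rho$ by collapsing the summands. Call the resulting manifold $M$, and let $U\subset M$ be the interior of the stabilized $N$. For $z\in\wt B$, let $U_R(z)\subset\wt U\subset\wt M$ be the preimage under $\rho$ of the open $R$-ball about $z$. We have:
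\begin{itemize}
\item[$(*)$] For each $z\in\wt B$ and $0\le j<d$, there is a simply connected open set $V$ with $U_{\beta(\delta_j)}(z)\subset V\subset U_{\delta_j}(z)$.
\end{itemize}
Indeed, take a star of $B^{\delta_j}$ containing the $2\beta(\delta_j)$-ball about $z$. Let $V$ be the interior of the union of the handles of the simplices of $\wt K$ in this star. It is simply connected because the star is contractible. The first inclusion holds because the mesh is less than $\beta(\delta_j)$.

Each lift $w$ of a member of $Z$ has a position $|w|$, that of the corresponding basis element of $H(F')$. The class of $w$ is a sum of standard spheres lying in $U_{2\eps}(|w|)$. By $(*)$, we may tube parallel copies of these together inside $U_{R_1}(|w|)$, along arcs missing $Z_0$. We represent $Z$ by these spheres.

For $1\le i\le d$, let $\wh Z_i$ be the union of the lifted spheres with position in $B_i$, and let $Z_i$ be its image in $M$. Each $Z_i$ is a hyperbolic family, and $Z=Z_1\cup\dots\cup Z_d$. Define $\wh Z_0$ by lifting each pair of $Z_0$ to a double point lying in $\Omega$. By Lemma~\ref{lem:thicken}(3), $\rho(\wh Z_0\cap\wt U)\subset C_0$. So the following conditions hold for $j=1$.
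\begin{itemize}
\item[(a$_j$)] Each lift $w$ of a sphere of $Z$ lies in $U_{R_j}(|w|)$.
\item[(b$_j$)] The translates of $\wh Z_0$ are pairwise disjoint, and $\rho(\wh Z_0\cap\wt U)$ lies within $R_j$ of $C_0$.
\item[(c$_j$)] The families $Z_1,\dots,Z_j$ are pairwise disjoint, and $Z_0$ is disjoint from all of $Z$.
\end{itemize}
By (a$_j$), the set $\rho(\wh Z_i)$ has diameter at most $3$ for $i\geq1$. So the translates of $\wh Z_i$ are pairwise disjoint. Hence the conditions for $j=d$ imply that $Z\cup Z_0$ is null. It remains to pass from $j$ to $j+1$ by a homotopy.

\emph{Step 3: killing meridians.}
Write $R=R_j$ and $\delta=\delta_j$, so that $R\le\delta$. Put $Y=Z_1\cup\dots\cup Z_j$ and $\Sigma=Z_0\cup Y$. Label each lifted sphere of $\Sigma$ by the translate $g\wh Z_i$ to which it belongs.

Fix a lift $w$ of a sphere of $Y$. By $(*)$, choose a simply connected open set $V_w$ with
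\[
U_{(2\ell+1)R}(|w|)\subset V_w\subset U_\delta(|w|).
\]
The part of $g\wh Z_i$ in $\wt U$ maps into $gC$, so at most $\ell$ labels meet $V_w$. Put $P=\pi_1(V_w-\wt\Sigma)$, and define $Q$ as in Lemma~\ref{lem:milnor}. We claim that the meridian of $w$ lies in $Q$.

For $0\le t\le2\ell R$, consider the spheres of $\wt Y$ with position within $t$ of $|w|$. They lie entirely in $V_w$. Let $A(t)\le P$ be the normal closure of their meridians.

Suppose $t\le2(\ell-1)R$, and let $v$ be one of these spheres. Let $v^*$ be a small generic push-off of its dual sphere, which has the same position. Then $v^*$ lies in $V_w$ and misses $\wt Z_0$. It meets only spheres of $\wt Y$ with position within $t+2R$ of $|w|$. Its algebraic intersection number is $\pm1$ with $v$, and $0$ with every other sphere of $\wt Y$.

Puncturing $v^*$ at its intersection points gives a relation in $P$, namely a product of conjugates of the corresponding meridians. Modulo $[A(t+2R),P]$ these meridians are central, so the relation says that the meridian of $v$ is trivial. Therefore
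\[
A(t)\subset[A(t+2R),P].
\]
Applying this $\ell$ times puts $A(0)$ in the $(\ell+1)$-st term of the lower central series of $P$. The claim follows from Lemma~\ref{lem:milnor}(1).

For one lift $w$ of each sphere of $Y$, choose arcs in $V_w$ as in Lemma~\ref{lem:milnor}(2). All of these arcs are chosen with respect to the present $\Sigma$. By general position, their images in $M$ are disjointly embedded and meet the spheres only at their endpoints. Make all the finger moves at once, thinly, and obtain $\Sigma'$. By Lemma~\ref{lem:milnor}(3), a meridian of each $w$ bounds a singular disc
\[
\Delta_w\subset V_w-\wt\Sigma'.
\]
Put $\Delta_{gw}=g\Delta_w$.

The new double points join sheets with equal labels. So distinct labels remain disjoint, and the fingers miss $Z_{j+1},\dots,Z_d$. Each finger stays within $2\delta$ of its foot, as measured by $\rho$. Hence each sphere $w$ of $\wt Y$ now lies in $U_{R+2\delta}(|w|)$, and (b$_{j+1}$) holds.

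\emph{Step 4: moving $Z_{j+1}$.}
Let $v$ be a sphere of $\wh Z_{j+1}$. It misses $\wt Z_0$. At each intersection point with a sphere $w$ of $\wt Y$, remove a small disc from $v$. Replace it by a thin tube along $w$ to the chosen meridian, capped off by $\Delta_w$. The new sphere misses $\wt\Sigma'$. Since $|w|$ is within $2R$ of $|v|$, and $3R+2\delta\le R_{j+1}$, it lies in $U_{R_{j+1}}(|v|)$.

Let $c_w$ be the sphere formed by $\Delta_w$ and a meridional disc of $w$. The class of $v$ in $H_2(\wt M)=\pi_2(M)$ has changed by $\sum_w\pm(v\cdot w)\,c_w$. This is zero, because $Z_{j+1}$ is orthogonal to $Y$. Project the new spheres to $M$ and make them generic. Conditions (a$_{j+1}$)--(c$_{j+1}$) now hold, which completes the induction.
\end{proof}

\section{A separation theorem for finite groups}\label{sec:finite}

For a finite subgroup, we cannot separate translates by making them small. Instead we make the complement of $Z_0$ have good fundamental group.

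\begin{thm}\label{thm:finite}
Let $M$ be a compact connected 4-manifold. Let $N\subset M$ be a compact connected codimension zero submanifold whose fundamental group $G$ is finite and injects into $\pi_1(M)$. Let $Z_0$ be a null hyperbolic family in $M$, transverse to $\partial N$. Let $Z$ be a hyperbolic family in $V=\operatorname{int}N$, disjoint from $Z_0$. Then $Z\cup Z_0$ is homotopic to a null family in $M$.
\end{thm}

\begin{proof}
Regard $\wt V$ as a subset of $\wt M$, and label the sheets of $\wt Z_0$ by the translates of $\wh Z_0$. Only finitely many labels meet $\wt V$, say $\ell$. Finger moves between sheets of the same label keep $Z_0$ null. We always make them away from $Z$.

Let $Q\le\pi_1(\wt V-\wt Z_0)$ be as in Lemma~\ref{lem:milnor}. It is normal in $\pi_1(V-Z_0)$. The quotient $\Pi$ is finitely generated and virtually nilpotent, hence finitely presented and good. So $Q$ is normally generated by finitely many elements. After finitely many finger moves we have
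\[
\pi_1(V-Z_0)=\Pi.
\]
Further moves between sheets of the same label do not change this group.

It suffices to find a hyperbolic family in $V-Z_0$, over $\Z\Pi$, that is homotopic to $Z$ in $V$. Theorem~\ref{thm:FQ}(1) then makes it standard in $V-Z_0$, and its union with $Z_0$ is null.

Let $I$ be the kernel of $\Z\Pi\to\Z G$. Let $J$ be the additive span of the elements
\[
g(m-1)(m'-1)h,
\]
where $g,h\in\Pi$ and $m,m'$ are meridians with the same label. We claim $I^{\ell+1}\subset J$. The ideal $I^{\ell+1}$ is spanned by products $g(m_1-1)\cdots(m_{\ell+1}-1)$ with each $m_i$ a meridian. Two of these meridians have the same label. The factors between them expand into elements of $\ker(\Pi\to G)$. Conjugation by such elements preserves labels, so they can be moved to the left. This proves the claim.

\emph{Step 1: approximation.}
Write $Z=\{z_u\}$, with the spheres framed. Their quadratic form $(\lambda,\mu)$ over $\Z\Pi$ is given by a matrix $\psi$, defined modulo matrices $\chi-\chi^*$. We may take $\psi=\psi_0+\theta$, where $\psi_0$ is the standard hyperbolic matrix and $\theta$ has entries in $I$.

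We apply Wall's successive approximation \cite{WallIII}. Put $\lambda_0=\psi_0+\psi_0^*$, so that $\lambda_0^2=1$. Suppose $\theta$ has entries in $I^k$. Replace the spheres by the linear combinations given by $T=1-\theta\lambda_0$. Their classes in $\pi_2(V)$ do not change, and
\[
T\psi T^*\equiv\psi_0+\theta-\theta\lambda_0\psi_0-\psi_0\lambda_0\theta^*\pmod{I^{2k}}.
\]
The last term is equivalent to $\theta\lambda_0\psi_0^*$, and $\theta\lambda_0(\psi_0+\psi_0^*)=\theta$. So the new error has entries in $I^{2k}$. After finitely many repetitions, $\theta$ has entries in $J$.

\emph{Step 2: removing the error.}
We use the Whitney spheres of Schneiderman and Teichner \cite{ST}. Consider a term $\pm g(m-1)(m'-1)h$ of an entry $\theta_{uv}$. Choose a tripod in $V$ whose legs end on $Z_0$, $Z_0$ and $z_v$, and realize $m$, $m'$ and $h$. Its regular neighborhood is a 4-ball $E$ meeting the surfaces in three standard discs.

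The Borromean rings become an unlink after two crossing changes between the first two components. Run this homotopy backwards and then forwards in a collar of $\partial E$. This changes $Z_0$ by two finger moves between sheets of the same label, and leaves $Z$ fixed. Now a concentric 3-sphere in $E$ meets the three discs in the Borromean rings. Let $c$ be a 2-sphere in this 3-sphere that splits the first two components.

The sphere $c$ is embedded, framed, disjoint from $Z_0$, and null-homotopic in $V$. Among the spheres of $Z$, it meets only $z_v$. The third Borromean component represents the commutator of the meridians of the first two. Reading along this word, it crosses $c$ with group elements
\[
m,\quad mm',\quad mm'm^{-1},\quad 1
\]
and alternating signs. The image of $\pi_1(E-Z_0)$ in $\Pi$ is abelian, so these add up to $\pm(m-1)(m'-1)$. With a suitable whisker and orientation of $c$, we obtain
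\[
\lambda(c,z_v)=(m-1)(m'-1)h.
\]
Replacing $z_u$ by $z_u\mp gc$ therefore cancels the chosen term. This includes the case $u=v$, since $\mu(z_u\mp gc)=\mu(z_u)\mp g\lambda(c,z_u)$.

Do this for all terms at once, using disjoint tripods. The spheres $c$ are disjoint, so no further terms arise. The resulting family is hyperbolic over $\Z\Pi$ and homotopic to $Z$ in $V$.
\end{proof}

\section{Proofs for the surgery sequence}\label{sec:proofs}

The identification $\cN(X)=H_4(X;\Lc)$ is natural for codimension zero inclusions. For composable normal maps, it satisfies $\eta(g\circ f)=\eta(g)+g_*\eta(f)$ \cite{RanTOP,RanComp}.

\begin{proof}[Proof of Theorem~\ref{thm:real}(1) and (3)]
The end of each bordism is again a 4-manifold with the same $\pi$ and $\omega$. Obstructions and torsions add when bordisms are stacked. So it suffices to treat each type of generator separately.

A class in $H_5(B\pi;\bL)$ is carried by a finite complex $B$. Since $\pi$ is finitely presented, we may take $\pi_1(B)=\pi$. Choose $\eps$ by Theorem~\ref{thm:separate}. Then apply Proposition~\ref{prop:squeeze} and Lemma~\ref{lem:wall}(1).

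Next let $G\le\pi$ be finite. Choose a finite 2-complex $K$ with $\pi_1(K)=G$ and a map $K\to X$ inducing the inclusion. Take $N$ and $Z_0$ from Lemma~\ref{lem:thicken}, and add $k$ copies of $S^2\times S^2$ to $N$ away from $Z_0$.

An element of $L_5^h(G)$ is given by a hyperbolic basis of $H((\Z G)^k)$. An element of $\Wh(G)$ gives such a basis too: take the $a_i$ to be the corresponding basis of the dual summand, and the $b_i$ its dual basis. In either case, tube parallel copies of the standard spheres inside the stabilized $N$, avoiding $Z_0$. Theorem~\ref{thm:finite} applies to this family, and Lemma~\ref{lem:wall} finishes the proof.
\end{proof}

The next argument borrows from the codimension two surgery of Cappell and Shaneson \cite{CS}.

\begin{proof}[Proof of Theorem~\ref{thm:real}(2)]
We may assume $K$ is simplicial and $\phi$ is generic. Take $N\subset X_1$ and $Z_0$ from Lemma~\ref{lem:thicken}. Write $Z_0\cap N=\bigsqcup D_i$. Let $\nu_i=D_i\times D^2$ be disjoint tubular neighborhoods, and let $N_0$ be the closure of their complement in $N$.

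Represent $x\in\cN(N)$ by a normal map $f:Y\to N$ transverse to the $D_i$. After a normal bordism, each $S_i=f^{-1}(D_i)$ is connected. It is an orientable surface with one boundary circle, and $f^{-1}(\nu_i)=S_i\times D^2$.

Place a symplectic system of circles of $S_i$ disjointly in $S_i\times S^1$. Do normal surgery on push-offs of these circles in $f^{-1}(N_0)$. The circles now bound disjoint embedded discs in $f^{-1}(N_0)$, which $f$ maps into a collar of $D_i\times S^1$. Let $E_i$ be the union of $S_i\times D^2$ with the 2-handles thickening these discs. Then $E_i$ is contractible.

Let $Y_0$ be the closure of $Y-\bigcup E_i$, and put $T_i=E_i\cap Y_0$. After a homotopy rel boundary, $f(E_i)\subset\nu_i$ and $f(Y_0)\subset N_0$. By Lefschetz duality, $H_*(E_i,T_i)$ is $\Z$, concentrated in degree $2$. A meridional disc of $S_i$ maps to a generator of $H_2(\nu_i,D_i\times S^1)$. Hence
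\[
f_*:H_*(E_i,T_i)\xrightarrow{\ \cong\ }H_*(\nu_i,D_i\times S^1).
\]

By surgery in the interior of $Y_0$, make the degree one map $Y_0\to N_0$ 2-connected. Van Kampen's theorem gives $\pi_1(Y)\cong G$. Excision and the five lemma give
\[
H_3(N_0,Y_0;\Z G)\cong H_3(N,Y;\Z G)=K_2(f).
\]
By the relative Hurewicz theorem, $\pi_3(N_0,Y_0)$ maps onto this group. So every class of the surgery kernel $K_2(f)$ is represented by a sphere in $Y_0$. The obstruction of $f$ is zero. After trivial surgeries in $Y_0$, the kernel therefore has a basis $Z$ that is a hyperbolic family of $Y$ and lies in the interior of $Y_0$.

Put $M=(X_1-\operatorname{int}N)\cup Y$. Form $Z_0'\subset M$ from $Z_0$ by replacing each $D_i$ with an immersed disc in $E_i$. Since the $E_i$ are disjoint and contractible, all loops in $Z_0'$ are null-homotopic in $M$. In particular $\wt\mu$ vanishes on its spheres.

The map $M\to X_1$ carries $Z_0'$ to $Z_0$ up to homotopy. Also $Z_0'$ is disjoint from $Z$, hence orthogonal to the kernel of this map. So $Z_0'$ has the same intersection numbers as $Z_0$. Thus $Z_0'$ is a null hyperbolic family, and $Z\cup Z_0'$ is a basis of the kernel of the 2-connected normal map
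\[
M\longrightarrow X_1\longrightarrow X.
\]
The second map is normally bordant to the identity, so the composite has normal invariant $\phi_*x$.

By Theorem~\ref{thm:finite}, applied to $Y\subset M$, the family $Z\cup Z_0'$ is homotopic to a null family. By Theorem~\ref{thm:FQ}(2), it becomes standard after an $s$-cobordism. Surgery on one sphere of each pair yields the required homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) follows from Part (1) and Theorem~\ref{thm:old}(1) and (3). For Part (1), write
\[
\pi=\Gamma*G_1*\cdots*G_n,
\]
with $\Gamma$ torsionfree of class $FJ$ and each $G_i$ finite. By hypothesis, $\omega$ is trivial on each $G_i$. So $L_*^h(G_i)=L_*(1)\oplus\wt L_*^h(G_i)$. Cappell's Mayer--Vietoris theorem \cite{Cappell} gives
\[
L_q^h(\pi)=L_q^h(\Gamma)\oplus\bigoplus_i\wt L_q^h(G_i)\oplus U_q,
\]
where $U_q$ is a sum of groups $\mathrm{UNil}_q^h$ of free products. We have $U_5=0$. This is due to Cappell when $\pi$ is 2-torsionfree. For the orientable case see \cite[\S4]{Khan}, which relies on work of Connolly--Ranicki, Bartels--L\"uck and Connolly--Davis. Also $\Wh(\pi)=\bigoplus_i\Wh(G_i)$ by Stallings \cite{Stallings}.

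Therefore Theorem~\ref{thm:real}(1) and (3) realize all of $L_5^h(\pi)$ and $\Wh(\pi)$. They do so on the domain of every structure $h:X'\to X$.

First, define $y\cdot h$ by composing $h$ with the end of a normal bordism realizing $y$ on $X'$. Two such bordisms glue to one with zero obstruction, which 5-dimensional surgery turns into an $h$-bordism. The same holds if $h$ is changed by an $h$-bordism. So this is a well-defined action.

A normal bordism from $\id_X$ to $h$, with obstruction $y$, shows that $h=y\cdot\id_X$. This gives exactness at $\cS^h(X)$. Likewise $y\cdot\id_X=\id_X$ exactly when $y$ is the obstruction of a normal bordism from $\id_X$ to itself. This gives exactness at $L_5^h(\pi)$.

Second, let $x\in\ker\sigma_4$, and let $u:X\to B\pi$ classify the universal cover. Assembly respects the decomposition
\[
H_4(B\pi;\Lc)=H_4(B\Gamma;\Lc)\oplus\bigoplus_i\wt H_4(BG_i;\Lc).
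\]
The group $H_4(B\Gamma;\Lc)$ has no odd torsion. After localization at $2$, it is a summand of $H_4(B\Gamma;\bL)$, by the Eilenberg--Mac\,Lane splitting of Taylor and Williams \cite{TW}. Since $\Gamma$ has class $FJ$, assembly is injective on this summand. Hence $u_*x$ is a sum of classes in the groups $\wt H_4(BG_i;\Lc)$, each assembling to zero.

Let $K_i$ be a finite 2-complex with fundamental group $G_i$, and let $\phi_i:K_i\to X$ lift $K_i\to B\pi$. The spectrum $\Lc$ has no homotopy below degree $2$. So these classes lift to classes $x_i\in H_4(K_i;\Lc)$, which again assemble to zero. The difference $x-\sum\phi_{i*}x_i$ comes from
\[
H_5(B\pi,X;\Lc)=H_3(B\pi,X;\Z/2).
\]
Build $B\pi$ from $X$ by attaching cells of dimension at least $3$. The last group is generated by the 3-cells. So the difference is a sum of images of classes in $\wt H_4(S^2;\Lc)$, and these assemble to $0\in L_4(1)$.

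Thus $x$ is a finite sum of classes $\phi_*x'$ of the type in Theorem~\ref{thm:real}(2). We realize them one at a time. Suppose $h:X'\to X$ realizes a partial sum. Apply the theorem to $h^{-1}\phi:K\to X'$ to obtain $h':X''\to X'$. Then $\eta(h\circ h')=\eta(h)+\phi_*x'$. So $x$ is the normal invariant of a homotopy equivalence. Conversely, homotopy equivalences have zero surgery obstruction. The sequence is therefore exact at $\cN(X)$, and $X$ has class $SES^h_+$.
\end{proof}

\end{document}
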